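\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\hM}{\widehat{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[A characterization of symmetric spaces]{Entropy, Lyapunov exponents, and a characterization of symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hM$ be a regular covering of a compact Riemannian manifold whose deck group is discrete and Zariski dense in a semisimple Lie group $G$. Its bottom of spectrum satisfies $4\lambda_0\le\chi$, where $\chi$ is the sum of the positive Brownian Lyapunov exponents of the adjoint representation. We determine all cases of equality, in every rank and with no assumption on curvature. For simple $G$ they are, up to scale, the Riemannian submersions with minimal fibers onto the symmetric space. It follows that on a compact locally symmetric manifold of noncompact type, the symmetric metric is the only one that maximizes $\lambda_0$ of the universal covering among metrics with no shorter closed geodesics. We also find metrics on a product of three hyperbolic surfaces which are not locally symmetric, although $4\lambda_0$ equals the square of the volume entropy.
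\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold and $\hM$ a connected regular covering with deck group $\Gamma$. Denote by $\lambda_0$ the bottom of the spectrum of $\hM$, by $h$ its volume entropy, and by $p(t,x,y)$ the heat kernel of $\partial_t=\Delta$. The linear drift and the Kaimanovich entropy \cite{K} are
\[
\ell=\lim_{t\to\infty}\frac1t\int_{\hM}p(t,x,y)\,d(x,y)\,dy,\qquad
\beta=-\lim_{t\to\infty}\frac1t\int_{\hM}p\log p\,dy .
\]
By \cite{L1,L2,Gu} one always has
\[
4\lambda_0\le\beta,\qquad \ell^2\le\beta\le\ell h\le h^2 .
\]
For a symmetric space of noncompact type all these numbers coincide. One would like to know how far the equalities characterize such spaces. Two kinds of answer are known.

\begin{theorem}[Wang \cite{W}]\label{wang}
If $\hM$ is the universal covering of $M^n$ and $Ric\ge-(n-1)$, then $4\lambda_0\le\beta\le(n-1)^2$. Equality in the last inequality forces $\hM=\mathbb H^n$.
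\end{theorem}

\begin{theorem}[Ledrappier \cite{L3}, Ledrappier--Shu \cite{LS}]\label{ls}
Suppose $M$ has no focal points and $\hM$ is its universal covering. If $4\lambda_0=h^2$ or $\ell^2=\beta$, then $M$ is locally symmetric.
\end{theorem}

Theorem \ref{wang} has been extended to the volume entropy \cite{LW}, to K\"ahler manifolds \cite{Mu}, and, under topological hypotheses, to scalar curvature bounds for $\lambda_0$ \cite{WZ}. In these results the model space has rank one. Theorem \ref{ls} allows every rank, but its factors of higher rank are recognized from the hypothesis on focal points alone, by rank rigidity. The equality is used only in rank one, through the theorems of Foulon--Labourie \cite{FL}, Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}. We know of no earlier result in which these equalities single out a symmetric metric of higher rank among arbitrary metrics. Our aim is to prove one.

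Let $G$ be a connected semisimple Lie group with trivial center and no compact factor. Let $Y=Y_1\times\dots\times Y_s$ be its symmetric space, split into irreducible factors, with an invariant metric $g_0=\sum g_i$. Write $n_i$ and $h_i$ for the dimension and the volume entropy of $Y_i$, and put $h_0^2=\sum h_i^2=4\lambda_0(Y)$. Unless we say otherwise, we assume that
\begin{center}
\emph{the deck group $\Gamma$ is a discrete Zariski dense subgroup of $G$.}
\end{center}
By Corlette \cite{C} there is a unique equivariant harmonic map $f:\hM\to Y$. Let $2\rho$ be the sum of the positive restricted roots, counted with multiplicity, and let $r(z,z')$ be the value of $2\rho$ on the vector-valued distance from $z$ to $z'$. The number
\[
\chi=\lim_{t\to\infty}\frac1t\int_{\hM}p(t,x,y)\,r(f(x),f(y))\,dy
\]
is the sum of the positive Lyapunov exponents of the adjoint flat bundle along Brownian paths. It depends only on $g$ and the representation.

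\begin{theorem}[Main Theorem]\label{main}
We have $4\lambda_0\le\beta\le\chi$. The equality $4\lambda_0=\chi$ holds if and only if there are functions $c_i\ge0$ on $M$ such that
\begin{equation}\label{sub}
df\circ df^*=\bigoplus_{i=1}^s c_i\,\mathrm{Id}_{TY_i}
\qquad\text{and}\qquad \sum_{i=1}^s c_ih_i^2\ \text{ is constant}.
\end{equation}
In that case $f$ is onto, $\Gamma$ is a cocompact lattice, and $4\lambda_0=\beta=\ell^2=h^2=\chi$.
\end{theorem}

When $G$ is simple, (\ref{sub}) says that $f$ is a Riemannian submersion with minimal fibers, after rescaling $g_0$. The inequality $\beta\le\chi$ is the Brownian form of an inequality of Ledrappier \cite{L0}; what is new is the case of equality. Nothing is assumed about the curvature or the dimension of $M$.

The first application is a counterpart of Theorem \ref{wang} for every symmetric space of noncompact type, with a lower bound on lengths in place of the lower bound on Ricci curvature. Put $|\gamma|_0=\inf_z d_Y(z,\gamma z)$.

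\begin{theorem}\label{length}
Suppose $d(x,\gamma x)\ge|\gamma|_0$ for all $x\in\hM$ and $\gamma\in\Gamma$. Then $4\lambda_0\le\beta\le h_0^2$. Either of $4\lambda_0$ and $\beta$ equals $h_0^2$ if and only if $f$ is a Riemannian submersion with minimal fibers.

In particular, let $g$ be any metric on a compact manifold $\Gamma\backslash Y$ whose marked length spectrum is at least that of $g_0$. Then $\lambda_0(Y,g)\le\lambda_0(Y,g_0)$, with equality only if $g$ is isometric to $g_0$.
\end{theorem}

The second application concerns Theorem \ref{ls}. Brownian motion defines a harmonic measure on the Furstenberg boundary $F$ of $Y$ (Lemma \ref{harm}).

\begin{theorem}\label{rigid}
Let $M=\Gamma\backslash Y$ be a compact manifold and $\hM=Y$.
\begin{enumerate}
\item Suppose that $\Gamma$ is irreducible or that $s\le2$. Let $g$ be any metric with $4\lambda_0=\beta$ (for instance, with $4\lambda_0=h^2$) whose harmonic measure is not singular to Lebesgue measure. Then $g$ is locally symmetric.
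\item If $\Gamma$ is reducible and $s\ge3$, there are metrics arbitrarily $C^\infty$ close to $g_0$ which are not locally symmetric, have smooth harmonic measure, and satisfy $4\lambda_0=\beta=\ell^2=h^2$.
\end{enumerate}
\end{theorem}

So Theorem \ref{ls} fails without its hypothesis on focal points, even near a symmetric metric. The simplest example is the metric
\[
e^{2u}g_1+e^{-2u}g_2+(3-2\cosh 2u)^{-1}g_3
\]
on a product of three hyperbolic surfaces, where $u$ is any small nonconstant function on the third factor. It has $4\lambda_0=h^2=3$.

We do not know whether the hypothesis on the harmonic measure in Theorem \ref{rigid}(1) can be dropped for irreducible lattices of higher rank. The classification of all compact manifolds with $4\lambda_0=h^2$ is therefore not achieved here. Along the way we do show that $4\lambda_0=\beta$ is equivalent to $\ell^2=\beta$ for every regular covering (Proposition \ref{equiv}). Thus $4\lambda_0=\beta$ can be added to the list in Theorem \ref{ls}, which answers a question in \cite{L3,LS}.

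The proof uses neither rank rigidity nor \cite{FL,BFL,BCG}. Section 2 sets up the harmonic measure. In Section 3 we prove the inequalities, and show that equality produces a family of smooth Busemann functions indexed by $F$. In Section 4 a maximum principle identifies them with the Busemann functions of $Y$, pulled back by $f$. Section 5 contains the applications. Two ideas are borrowed. The explicit correction of a cocycle in Section 3 is modeled on Benoist--Quint \cite{BQ1}. The pairing of maxima with minima at antipodal points in Section 4 occurs, in negative curvature, in the work of Biswas on M\"obius maps \cite{Bi}.

\section{Harmonic functions and the Furstenberg boundary}

We begin with a linear model of the boundary. Let $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ be an Iwasawa decomposition and $q=\dim\mathfrak n$. Let $\mathcal C\subset\Lambda^q\mathfrak g$ be the union of the $G$-translates of $\Lambda^q\mathfrak n\setminus\{0\}$. The lines in $\mathcal C$ form the Furstenberg boundary $F=G/P$. Throughout, $v$ and $w$ denote vectors in the lines $\xi$ and $\eta$. Since $\Gamma$ is Zariski dense, so is each of its orbits in $F$.

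The Killing form induces an invariant bilinear form $\langle\,,\rangle$ on $\Lambda^q\mathfrak g$. The Cartan involution $\theta_z$ at $z\in Y$ preserves $\mathcal C$ and defines a Euclidean norm $\|v\|_z^2=(-1)^q\langle v,\theta_zv\rangle$. Put
\[
B_v(z)=\log\|v\|_z,\qquad a(z;\xi,\eta)=\log\frac{\|v\|_z\|w\|_z}{|\langle v,w\rangle|}\in[0,\infty].
\]
The function $B_v$ is $h_0$ times a Busemann function in the direction of $\rho$. We use the following standard facts.
\begin{itemize}
\item $B_v(z)=\sum B^i_v(z_i)$, with $|\nabla B^i_v|^2=\Delta B_v^i=h_i^2$. The vectors $\nabla B_v(z)$, $v\in\mathcal C$, form a regular orbit of the stabilizer of $z$.
\item The probability measures $\omega_z$ on $F$ that are invariant under these stabilizers satisfy $d\omega_z/d\omega_{z'}=\|v\|_{z'}/\|v\|_z$.
\item $B_{\theta_zv}$ is $B_v$ composed with the geodesic symmetry at $z$. Hence
\begin{equation}\label{even}
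D^2B_{\theta_zv}(z)=D^2B_v(z).
\end{equation}
\item The maximum and minimum of $B_v(z')-B_v(z)$ over $v\in\mathcal C$ are $\pm r(z,z')$, and $C^{-1}d_Y\le r\le h_0d_Y$.
\end{itemize}
Here and below, $C$ denotes a constant depending only on the data. Choose $w$ at which the minimum $-r(z,z')$ is attained. Since $a(z';\xi,\eta)\ge0$, every $v$ satisfies
\begin{equation}\label{angle}
0\le r(z,z')-\big(B_v(z')-B_v(z)\big)\le a(z;\xi,\eta).
\end{equation}
In polar coordinates the volume density of $Y$ is at most $Ce^{r}$. Since $\Gamma$ is discrete and $M$ is compact, it follows that for $N=1+\operatorname{rank}Y$
\begin{equation}\label{count}
\sup_x\int_{\hM}e^{-r(f(x),f(y))}\big(1+r(f(x),f(y))\big)^{-N}dy<\infty .
\end{equation}

\begin{lemma}\label{harm}
There is a unique $\Gamma$-equivariant family of probability measures $\nu_x$ on $F$ that depends harmonically on $x\in\hM$. It is supported in every nonempty closed $\Gamma$-invariant subset of $F$, and
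\begin{equation}\label{reg}
\sup_{x,\eta}\int_Fa(f(x);\xi,\eta)\,d\nu_x(\xi)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Garnett's theorem \cite{Ga} gives such a family on any nonempty closed invariant subset; see also \cite[\S2]{L2}. Fix $o\in\hM$. Lyons and Sullivan \cite[Theorem 6]{LyS} construct probability measures $\mu_x$ on $\Gamma$, of full support and with an exponential moment, such that $H(x)=\sum\mu_x(\gamma)H(\gamma o)$ for every bounded harmonic function $H$. So $\nu_o$ determines the family and is $\mu_o$-stationary.

The span of $\mathcal C$ is an irreducible representation of $G$ whose highest weight space is a line. By Zariski density, $\Gamma$ acts on it proximally and strongly irreducibly. The stationary measure is therefore unique, and by Guivarc'h's regularity theorem $\sup_\eta\int e^{\varepsilon a(f(o);\xi,\eta)}d\nu_o(\xi)<\infty$ for some $\varepsilon>0$ \cite[Proposition 10.1 and Theorem 14.1]{BQ2}. Harnack's inequality and equivariance now give (\ref{reg}).
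\end{proof}

We call $\nu_x$ the harmonic measure. Write $\nu=\nu_o$ and $d\nu_x=k(x,\xi)\,d\nu$. For almost every $\xi$ the function $k(\cdot,\xi)$ is positive and harmonic. By Yau's gradient estimate and elliptic regularity, $\nabla\log k$ and all its derivatives are bounded.

The compact manifold $\X=(\hM\times F)/\Gamma$ is foliated by the images of the sets $\hM\times\{\xi\}$. It carries the probability measure $dm=k\,d\nu\,dx/\mathrm{vol}(M)$. The operators $\nabla$, $\dv$ and $\Delta$ always act along the leaves. Call a measurable function or vector field on $\X$ \emph{admissible} if it is smooth along almost every leaf, and it and each of its leafwise derivatives are bounded. For example, $\nabla\log k$ is admissible. For admissible $X$ a partition of unity on $M$ gives
\begin{equation}\label{green}
\int\big(\dv X+\langle X,\nabla\log k\rangle\big)\,dm=0 .
\end{equation}
Taking $X=\psi\nabla\log k$ and then $X=\nabla\psi$, we get for admissible $\psi$
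\begin{equation}\label{zero}
\int\langle\nabla\psi,\nabla\log k\rangle\,dm=\int\Delta\psi\,dm=0 .
\end{equation}

The same definitions make sense for an arbitrary regular covering if $F$ is replaced by the minimal Martin boundary with its harmonic measure. In that case $\int|\nabla\log k|^2dm=\beta$ by Kaimanovich's formula (\cite{K}; see \cite[\S3]{W}). The next lemma holds for both boundaries.

\begin{lemma}\label{hardy}
We have $4\lambda_0\le\int|\nabla\log k|^2dm$. If equality holds, then $|\nabla\log k|^2=4\lambda_0$ almost everywhere.
\end{lemma}

\begin{proof}
The action of $\Gamma$ on the boundary is amenable. For $F$ this holds because $\Gamma$ is discrete \cite[Theorem 5.4.1]{BO}. The other boundary is the Poisson boundary of a random walk on $\Gamma$ \cite{BP}, and there it is Zimmer's theorem \cite{Z}. So there are measurable families of probability measures $\pi_j^\xi$ on $\Gamma$, supported in finite sets depending only on $j$, such that $\|\gamma\pi_j^\xi-\pi_j^{\gamma\xi}\|_1\to0$ in measure for each $\gamma$; see \cite{AR}.

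Choose $0\le\vartheta\in C_c^\infty(\hM)$ with $\sum_\alpha\vartheta(\alpha x)=1$, and put
\[
\varphi_j(x,\xi)=\sum_{\alpha\in\Gamma}\vartheta(\alpha x)\sqrt{\pi_j^{\alpha\xi}(\alpha)} .
\]
This function has compact support in $x$, and $\varphi_j(\gamma x,\gamma\xi)=\sum_\alpha\vartheta(\alpha x)e_\alpha(\gamma)$, where $e_\alpha(\gamma)=\pi_j^{\alpha\xi}(\alpha\gamma^{-1})^{1/2}$. The $e_\alpha$ are unit vectors in $\ell^2(\Gamma)$ with $\|e_\alpha-e_1\|^2\le\|\pi_j^{\alpha\xi}-\alpha\pi_j^\xi\|_1$. Hence, boundedly and in measure on $\X$,
\[
\sum_\gamma\varphi_j^2(\gamma x,\gamma\xi)\to1,\qquad\sum_\gamma|\nabla\varphi_j|^2(\gamma x,\gamma\xi)\to0 .
\]
Let $\psi$ be admissible. Apply the definition of $\lambda_0$ to $\varphi_j\psi\sqrt k$, integrate over $\xi$, and let $j\to\infty$. Using (\ref{zero}) for $\psi^2$, we obtain
\[
\lambda_0\int\psi^2dm\le\int\big|\nabla\psi+\tfrac12\psi\nabla\log k\big|^2dm=\int\big(|\nabla\psi|^2+\tfrac14\psi^2|\nabla\log k|^2\big)dm .
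\]
The choice $\psi=1$ gives the inequality. If it is an equality, the first variation at $\psi=1$ vanishes. In the direction $|\nabla\log k|^2-4\lambda_0$ this says that $\int(|\nabla\log k|^2-4\lambda_0)^2dm=0$.
\end{proof}

\begin{proposition}\label{equiv}
For any regular covering of a compact manifold, $4\lambda_0=\beta$ if and only if $\ell^2=\beta$.
\end{proposition}

\begin{proof}
We may assume $\beta>0$. If $4\lambda_0=\beta$, Lemma \ref{hardy} gives a positive harmonic function $k$ with $|\nabla\log k|^2=\beta$. The function $-\beta^{-1/2}\log k$ is $1$-Lipschitz and has Laplacian $\sqrt\beta$. So $\ell\ge\sqrt\beta$, and hence $\ell^2=\beta$.

If $\ell^2=\beta$, then by \cite[\S3]{L2} there is a horofunction $b$ for which $e^{-\ell b}$ is harmonic. As $|\nabla b|=1$, the positive function $e^{-\ell b/2}$ is an eigenfunction with eigenvalue $\ell^2/4$. So $4\lambda_0\ge\beta$.
\end{proof}

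\section{The entropy and the Lyapunov exponent}

We return to $F$ and put
\[
\sigma_v=B_v\circ f,\qquad\beta_F=\int|\nabla\log k|^2dm .
\]
The derivatives of $\sigma$ are defined on $\X$. Choose $(y_0,\xi)$ at random according to $m$, with $y_0$ in a fundamental domain, and run a Brownian motion $y_t$ from $y_0$ independently of $\xi$. Since $k$ is harmonic, the image of $(y_t,\xi)$ in $\X$ has law $m$ for every $t$. Put $R_t=r(f(y_0),f(y_t))$. By (\ref{angle}) and (\ref{reg}), the nonnegative quantity $R_t-\sigma_v(y_t)+\sigma_v(y_0)$ has bounded expectation. Therefore, by It\^o's formula and (\ref{green}),
\begin{equation}\label{chi}
\chi=\int\Delta\sigma\,dm=-\int\langle\nabla\sigma,\nabla\log k\rangle\,dm .
\end{equation}
The random variable
\[
D_t=(\sigma_v+\log k)(y_t)-(\sigma_v+\log k)(y_0)
\]
thus has expectation $(\chi-\beta_F)t$. We write $D_t^-$ for its negative part.

\begin{lemma}\label{chain}
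We have $4\lambda_0\le\beta_F\le\beta\le\chi$, and $\E D_t^-\le C\log t$ for $t\ge2$.
\end{lemma}

\begin{proof}
The first inequality is Lemma \ref{hardy}. The Gaussian upper bound for the heat kernel and the bound on $\nabla\log k$ give $p(1,z,x)k(x,\xi)\le Ck(z,\xi)$. Multiplying by $p(t-1,y,z)$ and integrating in $z$, we get $p(t,x,y)k(x,\xi)\le Ck(y,\xi)$. With $p_t=p(t,y_0,y_t)$ this reads
\begin{equation}\label{kp}
\log k(y_t,\xi)-\log k(y_0,\xi)\ge\log p_t-C .
\end{equation}
Taking expectations gives $\beta_F\le\beta$.

By (\ref{count}), the expectation of $e^{-R_t}(1+R_t)^{-N}/p_t$ is bounded. So is that of the positive part of its logarithm. Since $\E R_t\le Ct$, we obtain
\[
\E(\log p_t+R_t)^-\le C+N\,\E\log(1+R_t)\le C\log t .
\]
This gives $\beta\le\chi$. Finally, (\ref{kp}) shows that $D_t$ is at least $\log p_t+R_t$ minus a nonnegative variable of bounded expectation.
\end{proof}

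\begin{proposition}\label{tau}
Suppose $4\lambda_0=\chi$. Then there is a smooth $\Gamma$-invariant function $\tau_v(x)$ on $\hM\times\mathcal C$ such that $\tau_{tv}=\tau_v+\log|t|$ and
\[
|\nabla\tau_v|^2=\Delta\tau_v=\chi\qquad\text{for all }v\in\mathcal C .
\]
Moreover $\nabla\log k=-\nabla\tau$, the measure $m$ has a smooth positive density, and $\Gamma$ acts minimally on $F$.
\end{proposition}

\begin{proof}
By Lemmas \ref{hardy} and \ref{chain}, $|\nabla\log k|^2=-\Delta\log k=\chi$ almost everywhere.

\textbf{Step 1.} We correct $\sigma$ so that its Laplacian is constant. By (\ref{reg}) and the symmetry of $a$, the function
\[
\psi_1(x,\xi)=\int_Fa(f(x);\xi,\eta)\,d\nu_x(\eta)
\]
is admissible. Normalizing $\|w\|_{f(o)}=1$, we have
\[
\sigma_v(x)-\psi_1(x,\xi)=\int_F\log|\langle v,w\rangle|\,k(x,\eta)\,d\nu(\eta)-\int_F\sigma_w(x)\,k(x,\eta)\,d\nu(\eta).
\]
The first integral is harmonic in $x$. Hence
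\[
\Delta(\sigma_v-\psi_1)=-\int_F\big(\Delta\sigma_w+2\langle\nabla\sigma_w,\nabla\log k\rangle\big)\,d\nu_x(\eta).
\]
The right side is a smooth function on $M$ that does not depend on $\xi$, and its average is $\chi$ by (\ref{chi}). So there is $\psi_0\in C^\infty(M)$ such that $\tilde\sigma=\sigma-\psi_1+\psi_0$ satisfies $\Delta\tilde\sigma=\chi$.

\textbf{Step 2.} We show that $\nabla\tilde\sigma=-\nabla\log k$. The function $H=\tilde\sigma+\log k$ is harmonic in $x$, and $\nabla H$ is admissible. So $Z_t=H(y_t)-H(y_0)$ is a martingale with
\[
\E Z_t=0,\qquad\E Z_t^2=2t\int|\nabla H|^2dm,\qquad\E Z_t^4\le Ct^2 .
\]
As $Z_t-D_t$ is bounded, Lemma \ref{chain} gives $\E|Z_t|=2\E Z_t^-\le C\log t$. By H\"older's inequality,
\[
\E Z_t^2\le(\E|Z_t|)^{2/3}(\E Z_t^4)^{1/3}=o(t).
\]
Therefore $\nabla H=0$ almost everywhere.

\textbf{Step 3.} We construct a comparison function that is polynomial in $v$. Consider the continuous $\Gamma$-invariant functions $Q(x,v)$ on $\hM\times\mathcal C$ such that each $Q(x,\cdot)$ is the restriction of a quadratic form. They are the sections of a flat vector bundle of finite rank over $M$. The heat semigroup acts on them by compact operators and preserves the cone $\{Q\ge0\}$. This cone has the interior point $\|v\|_{f(x)}^2$.

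Let $Q\ge0$ be nonzero. Since $\Gamma$-orbits in $F$ are Zariski dense, $Q(\cdot,v)$ is not identically zero for any $v$. So $e^{t\Delta}Q>0$ everywhere for $t>0$. By the Krein--Rutman theorem there is a smooth $Q>0$ with $\Delta Q=\Lambda Q$ for some $\Lambda\in\mathbb R$.

\textbf{Step 4.} The function $u=\log Q-2\tilde\sigma$ is admissible. Steps 1 and 2 give $\Delta e^{2\tilde\sigma}=6\chi e^{2\tilde\sigma}$, and hence
\[
(\Lambda-6\chi)e^u=\Delta e^u-4\langle\nabla e^u,\nabla\log k\rangle .
\]
Integrating and using (\ref{zero}), we get $\Lambda=6\chi$. Dividing by $e^u$ and integrating again, we get $\int|\nabla u|^2dm=0$.

Thus $\tau=\frac12\log Q$ satisfies $\nabla\tau=-\nabla\log k$ almost everywhere. In particular $|\nabla Q|^2=4\chi Q^2$ for all $\xi$ in the support of $\nu$. This identity is polynomial in $v$ and the support is $\Gamma$-invariant, so it holds for all $v$. Together with $\Delta Q=6\chi Q$ it gives $|\nabla\tau|^2=\Delta\tau=\chi$.

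The functions $e^{-\tau_v}$ are now harmonic. So the equivariant family of measures
\[
e^{\sigma_v(x)-\tau_v(x)}\omega_{f(x)}=e^{-\tau_v(x)}\|v\|_{f(o)}\,\omega_{f(o)}
\]
depends harmonically on $x$. Its total mass is a harmonic function on $M$, hence constant. By Lemma \ref{harm} the family is a constant multiple of $\nu_x$, and the remaining assertions follow.
\end{proof}

\section{Proof of the main theorem}

For the next two lemmas we assume $4\lambda_0=\chi$. The difference $U=\tau-\sigma$ is a smooth function on $\X$, and we want to show that it is constant. The first lemma says that every direction has an antipode.

\begin{lemma}\label{antipode}
After adding a constant to $\tau$, we have for all $x$ and $\xi$
\[
\min_{\eta\in F}\big[U(x,\xi)+U(x,\eta)+a(f(x);\xi,\eta)\big]=0 .
\]
\end{lemma}

\begin{proof}
The expression in brackets is $A(x,\xi,\eta)=\tau_v(x)+\tau_w(x)-\log|\langle v,w\rangle|$. Its minimum $\alpha(x,\xi)$ is a continuous function on $\X$. The flow of $-\nabla\tau_v$ on $\X$ preserves $m$, because $\Delta\tau+\langle\nabla\tau,\nabla\log k\rangle=0$. For fixed $\eta$, the derivative of $A$ along this flow is
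\[
-\langle\nabla\tau_v,\nabla\tau_v+\nabla\tau_w\rangle=-\tfrac12|\nabla A|^2 ,
\]
since the two gradients have the same length. So $\alpha$ is nonincreasing along orbits. As $m$ is invariant and has full support, $\alpha$ is constant along orbits.

If $\eta$ attains the minimum at $(x,\xi)$, then $A(\cdot,\xi,\eta)$ cannot decrease along the orbit of $x$. So $\nabla A=0$ at $x$, and $\alpha(y,\xi)\le\alpha(x,\xi)+Cd(x,y)^2$ for all $x$ and $y$. Hence $\alpha$ does not depend on $x$. By minimality it is constant.
\end{proof}

\begin{lemma}\label{max}
With this normalization, $U=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} The map $\Theta(x,\xi)=(x,\theta_{f(x)}\xi)$ is a smooth involution of $\X$. Put $V=-U\circ\Theta$ and
\[
b(x;\xi,\xi')=a(f(x);\xi,\theta_{f(x)}\xi')=-\log\cos\angle(\xi,\xi'),
\]
where the angle between the two lines is measured with $\|\cdot\|_{f(x)}$. Lemma \ref{antipode} becomes
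\begin{equation}\label{conv}
U(x,\xi)=\max_{\xi'\in F}\big[V(x,\xi')-b(x;\xi,\xi')\big].
\end{equation}
Since $b\ge0$ vanishes on the diagonal, $\max U=\max V=-\min U$. It is therefore enough to show that $U$ is constant.

Define $L\psi=\Delta\psi$ and $L'\psi=(\Delta(\psi\circ\Theta))\circ\Theta$. These are second order operators on $\X$ with smooth coefficients, nonnegative principal symbols and no term of order zero. Put $\Phi=LU$. Because $f$ is harmonic,
\[
\Phi=\chi-\operatorname{tr}_gf^*D^2B_v .
\]
By (\ref{even}) we have $\Phi\circ\Theta=\Phi$. Hence
\begin{equation}\label{two}
LU=\Phi,\qquad L'V=-\Phi .
\end{equation}

\textbf{Step 2.} We claim that near the set $\mathcal K$ where $U$ attains its maximum,
\begin{equation}\label{ineq}
(L+L')U\ge-C|dU| ,
\end{equation}
where $dU$ is the full differential on $\X$.

Fix $(x,\xi)$ and let $\xi'$ attain the maximum in (\ref{conv}). Then $b(x;\xi,\xi')\le\max U-U(x,\xi)$, so $\xi'$ is close to $\xi$ when $(x,\xi)$ is close to $\mathcal K$. Work in one of finitely many product charts $(y,\zeta)$ of $\X$, and put $\delta=\xi'-\xi$. Near the diagonal
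\[
b(y;\zeta,\zeta+\delta)=\sum b_{ij}(y,\zeta,\delta)\,\delta_i\delta_j ,
\]
where the matrix $(b_{ij})$ is smooth and positive definite. The function $U(x,\cdot)+b(x;\cdot,\xi')$ has a minimum at $\xi$. Its first derivative vanishes there, which gives $|\delta|\le C|dU(x,\xi)|$.

Now keep $\delta$ fixed. By (\ref{conv}) the function
\[
(y,\zeta)\longmapsto U(y,\zeta)-V(y,\zeta+\delta)+b(y;\zeta,\zeta+\delta)
\]
is nonnegative and vanishes at $(x,\xi)$. So $L'$ of it is nonnegative at that point. The last term has $C^2$ norm $O(|\delta|^2)$, and $V$, $\Phi$ and the coefficients of $L'$ are smooth. Using (\ref{two}), we get
\[
L'U(x,\xi)\ge L'V(x,\xi')-C|\delta|=-\Phi(x,\xi')-C|\delta|\ge-\Phi(x,\xi)-C|\delta| .
\]
Adding $LU=\Phi$ proves (\ref{ineq}).

\textbf{Step 3.} Suppose that, in some chart, a closed ball with center $P_0$ meets $\mathcal K$ only at a boundary point $P_1$. We claim that the normal covector of the ball at $P_1$ vanishes on the leaf through $P_1$.

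If not, the symbol of $L$ is positive on this covector. For large $\kappa$ the barrier
\[
\varphi=e^{-\kappa|\cdot-P_0|^2}-e^{-\kappa|P_1-P_0|^2}
\]
then satisfies $(L+L')\varphi>C|d\varphi|$ on a small closed neighborhood of $P_1$, with $C$ as in (\ref{ineq}). For small $\varepsilon>0$ we have $U+\varepsilon\varphi<\max U$ on the boundary of this neighborhood. So $U+\varepsilon\varphi$ has an interior maximum. At that point $dU=-\varepsilon\,d\varphi$, and (\ref{ineq}) gives $(L+L')(U+\varepsilon\varphi)>0$, a contradiction.

By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, a closed set is invariant under the flow of any Lipschitz vector field that is annihilated by all its exterior normals. So $\mathcal K$ is a union of leaves. Since $\Gamma$ acts minimally on $F$, we conclude that $\mathcal K=\X$.
\end{proof}

One more consequence of (\ref{sub}) will be needed. Let $f_i$ be the component of $f$ in $Y_i$.

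\begin{lemma}\label{push}
Suppose (\ref{sub}) holds. The set where all $c_i>0$ is open, connected and of full measure. The measure $m_i=f_*(c_i\,dx)$ is the product of the volume of $Y_i$ with a measure on the other factors. The map $f$ is onto.
\end{lemma}

\begin{proof}
By Zariski density $f_i$ is not constant. Its differential solves the Dirac equation $(d+d^*)df_i=0$. By B\"ar's theorem \cite{Ba}, the zero set of $df_i$, which is that of $c_i$, has Hausdorff codimension at least two. This proves the first assertion.

The map $f$ is proper because $\Gamma$ is discrete. Let $X$ be a compactly supported vector field on $Y$ tangent to the factor $Y_i$. Harmonicity and (\ref{sub}) give
\[
0=\int_{\hM}\langle df,\nabla(X\circ f)\rangle\,dx=\int_Y\dv X\,dm_i .
\]
This proves the second assertion. The support of each $m_i$ is $f(\hM)$. So $f(\hM)$ is invariant under every factor of $G$, and $f$ is onto.
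\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequalities are in Lemma \ref{chain}. Suppose $4\lambda_0=\chi$. By Lemma \ref{max} we have $\sigma=\tau$. Hence, at $z=f(x)$,
\[
\langle df\,df^*\nabla B_v,\nabla B_v\rangle=|\nabla\sigma_v|^2=\chi\qquad\text{for all }v\in\mathcal C .
\]
So the quadratic form $df\,df^*$ on $T_zY$ is constant on a regular orbit of the isotropy group. By Kostant--Rallis \cite{KR}, every polynomial on $T_zY$ is a sum of products of invariant and $K$-harmonic polynomials, and a $K$-harmonic polynomial that vanishes on a regular orbit is zero. There are no linear invariants. So our form is an invariant form plus a $K$-harmonic one, and the latter vanishes. Invariant forms are scalar on each irreducible factor. This gives (\ref{sub}), with $\sum c_ih_i^2=\chi$.

Conversely, suppose (\ref{sub}) holds and $\sum c_ih_i^2=c$. As $f$ is harmonic, $|\nabla\sigma_v|^2=\Delta\sigma_v=c$. Then $\chi=c$ by (\ref{chi}). The function $e^{-\sigma_v/2}$ is a positive eigenfunction with eigenvalue $c/4$, so $4\lambda_0\ge\chi$ and equality holds.

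In this situation $r(f(x),f(y))\le\sqrt\chi\,d(x,y)$, because each $\sigma_v$ is $\sqrt\chi$-Lipschitz. So (\ref{count}) gives $h^2\le\chi$, and thus $h^2=4\lambda_0$. Proposition \ref{equiv} gives $\ell^2=\beta$. By Lemma \ref{push}, $f$ is onto, so $\Gamma$ is cocompact. Note also that $\nu_x=\omega_{f(x)}$, by Lemma \ref{harm}.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{length}]
By a theorem of Abels--Margulis--Soifer \cite{AMS}, in the form given by Benoist \cite{Be}, there is a finite set $S\subset\Gamma$ such that
\[
d_Y(f(o),\gamma f(o))\le\max_{\gamma'\in S}|\gamma\gamma'|_0+C\qquad\text{for all }\gamma\in\Gamma .
\]
The hypothesis therefore implies
\begin{equation}\label{dom}
d_Y(f(x),f(y))\le d(x,y)+C .
\end{equation}
Since $r\le h_0d_Y$, we get $\chi\le h_0\ell$. Together with $\ell^2\le\beta\le\chi$ this gives $4\lambda_0\le\beta\le\chi\le h_0^2$.

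If $4\lambda_0=h_0^2$, then $\beta=h_0^2$. If $\beta=h_0^2$, then $\chi=h_0^2$ and $\ell=h_0$, so $4\lambda_0=\beta=\chi$ by Proposition \ref{equiv}. In either case (\ref{sub}) holds with $\sum c_ih_i^2=h_0^2$, and $\nabla\log k=-\nabla\sigma$.

It remains to show that $c_i=1$. The vector field $X_i=\nabla(B_v^i\circ f)$ on $\X$ has length $h_i\sqrt{c_i}$. Its flow preserves $m$, since $\dv X_i=c_ih_i^2=\langle X_i,\nabla\sigma\rangle$. Along an orbit of duration $T$, the increase of $B_v^i\circ f$ is $h_i^2\int_0^Tc_i\,dt$. By (\ref{dom}) it is at most $h_i^2\int_0^T\sqrt{c_i}\,dt+C$. Integrating over $\X$ and letting $T\to\infty$, we get
\[
\int c_i\,dm\le\int\sqrt{c_i}\,dm\le\Big(\int c_i\,dm\Big)^{1/2}.
\]
Thus $\int c_i\,dm\le1$ for each $i$. As $\sum c_ih_i^2=\sum h_i^2$, all these inequalities are equalities, and $c_i=1$. So $f$ is a harmonic Riemannian submersion, that is, a Riemannian submersion with minimal fibers.

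The converse follows from Theorem \ref{main}. If $M=\Gamma\backslash Y$, such a submersion is a local isometry from a complete manifold onto $Y$, hence an isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
(1) The absolutely continuous parts of the $\nu_x$ form a nonzero equivariant harmonic family. By Lemma \ref{harm}, $\nu_x$ is therefore absolutely continuous. The density $\phi(x,\xi)=d\nu_x/d\omega_{f(x)}$ is a function on $\X$, positive $m$-almost everywhere, and
\[
D_t=\log\phi(y_t,\xi)-\log\phi(y_0,\xi).
\]
Both terms have a law that does not depend on $t$, so $D_t/t\to0$ in probability. Also $|D_t|\le Cd(y_0,y_t)$, so $D_t/t$ is bounded in $L^2$ for $t\ge1$. Hence $\chi-\beta_F=\lim\E D_t/t=0$. Lemma \ref{chain} now gives $\chi=\beta=4\lambda_0$, and (\ref{sub}) holds.

The equivariant map $f:Y\to Y$ is proper and has degree one. Its Jacobian has absolute value $J=\prod c_i^{n_i/2}$. By Lemma \ref{push} the Jacobian has constant sign on the set of regular points, so each regular value has exactly one preimage. The preimage $\Omega$ of the set of regular values is open and dense. For $x\in\Omega$ the density of $m_i$ at $f(x)$ is $c_i(x)/J(x)$. We claim that the $c_i$ are constant.

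Suppose $\Gamma$ is irreducible. The measure $m_i$ is invariant under $\Gamma$ and under the $i$th factor of $G$. These generate a dense subgroup, so $m_i$ is $G$-invariant and $c_i/J$ is constant on $\Omega$. As $\sum c_ih_i^2$ is constant, so are $J$ and the $c_i$.

Suppose $s=2$. Then $c_2$ is a decreasing affine function of $c_1$, and $c_i/J=\phi_i(c_1)$ for real analytic functions $\phi_1,\phi_2$ on the interval $(0,\chi/h_1^2)$. Neither is constant, because $\phi_1$ blows up as $c_2\to0$ and $\phi_2$ blows up as $c_1\to0$. Use $f$ to transfer the local product structure of $Y$ to $\Omega$. By Lemma \ref{push}, $\phi_i(c_1)$ is locally constant along $Y_i$, and hence so is $c_1$. This holds for $i=1,2$, so $dc_1=0$ on $\Omega$ and therefore everywhere.

In both cases $g=f^*(\sum c_i^{-1}g_i)$ with positive constants $c_i$, so $g$ is locally symmetric.

(2) Since $\Gamma$ is reducible, we can write $Y=Y'\times Y''$ so that $\Gamma$ projects to a cocompact lattice $\Gamma''$ acting on $Y''$, and so that $Y'$ has at least two factors, say $Y_1$ and $Y_2$. Let $g''$, $n''$ and $h''$ be the metric, the dimension and the volume entropy of $Y''$. On the plane
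\[
n_1t_1+n_2t_2+(n''-2)t_3=0
\]
the function $h_1^2e^{t_1}+h_2^2e^{t_2}+(h'')^2e^{t_3}$ is strictly convex, so it has at most one critical point. Its level sets therefore contain smooth arcs arbitrarily close to the origin. Let $(t_1,t_2,t_3)$ be a nonconstant $\Gamma''$-invariant map from $Y''$ to such an arc; it can be taken as small as we like in $C^\infty$.

Define $g$ by replacing $g_1$, $g_2$ and $g''$ in $g_0$ by $e^{-t_1}g_1$, $e^{-t_2}g_2$ and $e^{-t_3}g''$. The volume density of $g$ with respect to $g_0$ is $e^{-t_3}$. Hence
\[
\Delta_g=e^{t_1}\Delta_{Y_1}+e^{t_2}\Delta_{Y_2}+\dots+e^{t_3}\Delta_{Y''},
\]
where the dots stand for the Laplacians of the unchanged factors. So the identity map from $(Y,g)$ to $(Y,g_0)$ is harmonic and satisfies (\ref{sub}). By Theorem \ref{main} we have $4\lambda_0=\beta=\ell^2=h^2$, and the harmonic measure is $\omega_x$.

One of $t_1$ and $t_2$ is nonconstant, say $t_1$. The warping function $\varphi=e^{-t_1/2}$ is then bounded and nonconstant, so it is not convex on $(Y'',e^{-t_3}g'')$. A plane spanned by a unit vector $X$ tangent to $Y''$ and a vector tangent to $Y_1$ has sectional curvature $-D^2\varphi(X,X)/\varphi$, which is positive somewhere. A locally symmetric metric on a compact aspherical manifold has nonpositive curvature, so $g$ is not locally symmetric.
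\end{proof}

\end{document}
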